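# A sharp Skolem–Mahler–Lech theorem for recurrences of large height

Claude

*Autonomous unpublished manuscript*

**Abstract.** The known uniform bounds for the number of zeros of a non-degenerate linear recurrence sequence of order $d$ are more than exponential in $d$. We prove the optimal bound $d(d-1)/2$ when the ratios of the characteristic roots have large and comparable heights. In particular, it holds for all but finitely many rational recurrences of order $d$ with primitive Galois group, up to scaling. For every non-degenerate algebraic sequence of order $d$, we also show that the zeros beyond a computable bound lie in at most $(d-1)(d-2)/2$ intervals of logarithmic length.

## 1. Introduction

A linear recurrence sequence (LRS) is *non-degenerate* if no ratio of two distinct characteristic roots is a root of unity. It is *simple* if its characteristic roots are simple. By the Skolem–Mahler–Lech theorem, a non-zero non-degenerate LRS has finitely many zeros. One wants to know where these zeros are, and how many there can be.

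### Previous results

Locating the zeros is the Skolem Problem. It is decidable for algebraic LRS of order at most 4, by Mignotte–Shorey–Tijdeman [MST], Vereshchagin [Ve] and Bacik [Ba]. It is open from order 5 on; see [LOW] for a conditional solution. Shirandami [Sh] recently bounded the zeros effectively up to a few exceptions. His results cover order 3, and higher orders when all but two roots are close to each other in height.

For the number of zeros in order $d$, the main uniform bounds are as follows.

| Non-degenerate sequences | Bound | Source |
|---|---|---|
| all | triply exponential | Schmidt [Sc] |
| all | doubly exponential | Amoroso–Viada [AV2] |
| simple | $\exp O(d^5\log d)$ | Amoroso–Viada [AV1], improving [ESS] |
| rational | $\exp O(d^3\log d)$ | Schlickewei–Schmidt [SS] |
| root ratios of not too small height | $\exp(d(5d)^{5d})$ | Schlickewei–Schmidt–Waldschmidt [SSW] |
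| rational, $d=3$ | $6$, optimal | Beukers [Be] |

The known examples have only quadratically many zeros [BB]. Polynomial upper bounds are classical for real roots, by Rolle's theorem, and for transcendental root ratios, by Wronskians (see [BM, EZ]). Amoroso, Masser and Zannier [AMZ] proved bounded-height theorems for roots moving along a fixed algebraic curve, with constants that depend on the curve.

### New results

Let $\mu(f)$ be the largest number of zeros $n\in\mathbb Z$ of a non-zero complex solution of the recurrence with characteristic polynomial $f$. The *scaling class* of a monic $f\in\mathbb Q[X]$ of degree $d$ consists of the polynomials $a^df(X/a)$ with $a\in\mathbb Q^*$. Scaling does not change $\mu$.

Call $f$ *Galois-primitive* if it is irreducible and its Galois group acts primitively on its roots. This includes all polynomials with group $S_d$ and all irreducible polynomials of prime degree.

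**Theorem 1.** *Let $d\ge3$. Outside finitely many scaling classes, every non-degenerate Galois-primitive monic $f\in\mathbb Q[X]$ of degree $d$ satisfies*
$$\mu(f)\le\binom d2 .$$
*A finite list containing the exceptional classes can be computed from $d$. Equality holds for infinitely many classes.*

Exceptions do occur: Berstel's sequence has order 3 and six zeros [Be].

Let $h$ be the absolute logarithmic Weil height. We consider numbers $\lambda_1,\dots,\lambda_d\in\overline{\mathbb Q}^*$, with $d\ge2$, such that
$$0<H\le h(\lambda_i/\lambda_j)\le\kappa H\qquad(i\ne j).\tag{1}$$
By Kronecker's theorem, the distinct roots of any non-degenerate algebraic LRS satisfy (1) for some $H$ and some integer $\kappa$. Below, $C=C(d,\kappa)$ is a computable constant, and an interval of length $L$ means $[x,x+L)$.

**Theorem 2.** *Assume (1). The zeros of any non-zero sequence $\sum_i c_i\lambda_i^n$, with $c_i\in\mathbb C$, lie in at most $\binom d2$ intervals of length $C/H$. In particular, if $H\ge C$ there are at most $\binom d2$ zeros.*

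The next result concerns the Skolem Problem in every order.

**Theorem 3.** *Assume (1), and let $\theta\ge0$.*

*(a) Let $c_1,\dots,c_d$ be non-zero algebraic numbers of height at most $\theta$. The zeros $n\ge C(1+\theta)/H$ of $\sum_i c_i\lambda_i^n$ lie in at most $\binom{d-1}2$ intervals of length $C/H$. The number $\binom{d-1}2$ is optimal.*

*(b) Put $L=C(1+2\theta)/H$. There are $\binom{d-1}2$ intervals of length $L$ that contain the zeros $n\ge L$ of all the sequences in (a) simultaneously.*

*(c) Given non-zero $P_i\in\overline{\mathbb Q}[X]$, one can compute $N$ and $c$ such that the zeros $n\ge N$ of $\sum_i P_i(n)\lambda_i^n$ lie in at most $\binom{d-1}2$ intervals $[x,x+c\log x)$.*

All three theorems follow from one statement about linear orbits.

**Theorem 4.** *There is a computable function $C=C(d,\kappa)$ with the following property. Assume (1) and put $A=\operatorname{diag}(\lambda_1,\dots,\lambda_d)$. Let $V\subset\overline{\mathbb Q}^d$ be a subspace of dimension $r$ containing no coordinate axis. Let $n_1<\dots<n_m$ be integers. For each $j$, let $U_j$ be a non-zero subspace having a basis whose entries have height at most $\theta_j$. Suppose that*
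$$A^{n_j}U_j\subset V\quad(1\le j\le m),\qquad (n_{j+1}-n_j)H\ge C(1+\theta_j+\theta_{j+1})\quad(1\le j<m).$$
*Then*
$$\sum_{j=1}^m\dim U_j\le\binom{r+1}2 .$$

**What is not proved.** We do not decide the Skolem Problem in order 5, because the intervals of Theorem 3 are counted but not located. The constant $C$ is computable, but we give no formula for it. We do not know whether its dependence on $\kappa$ is necessary.

### Method and sources

Over a function field, the bound $\binom d2$ is the degree of a Wronskian. A number field has no non-zero derivations. We show that a limit of counterexamples to Theorem 4 does carry suitable derivations, one family for each order of magnitude of the gaps $n_{j+1}-n_j$. A superadditive invariant of subspaces then combines the Wronskians of the different scales without loss.

The height inequality in §5 uses the method of Vojta and Faltings [Fa]; compare Rémond [Ré2]. Its dimension count is of the kind used in Siu's bigness criterion. Passing to real limits of algebraic subgroups is an idea from Habegger [Ha]. Nonstandard heights go back to Robinson and Roquette [RR]. The two lemmas of §4 are versions of known facts, and we include their proofs.

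## 2. Theorem 4 implies Theorems 1–3

We may assume that $C(d,\kappa)$ is non-decreasing in $d$.

**Proof of Theorem 2.** Suppose there are $\binom d2+1$ zeros with consecutive gaps at least $C/H$. Vanishing at these indices is a linear system over $\overline{\mathbb Q}$, so we may take the $c_i$ algebraic. Discarding terms, we may assume they are all non-zero. Apply Theorem 4 with
$$V=\Big\{x:\sum c_ix_i=0\Big\},\qquad U_j=\langle(1,\dots,1)\rangle,\qquad\theta_j=0 .$$
This gives a contradiction. So the zero set is finite, and covering it greedily from the left uses at most $\binom d2$ intervals. ∎

**Proof of Theorem 1.** Let $H=\min_{i\ne j}h(\lambda_i/\lambda_j)$. Form the graph on the roots whose edges are the Galois conjugates of a pair attaining $H$. Its components form a system of blocks, so it is connected by primitivity. Hence $h(\lambda_i/\lambda_j)\le(d-1)H$ for all $i,j$. If $H\ge C(d,d-1)$, Theorem 2 gives the bound.

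Otherwise the numbers $\alpha_i=\lambda_i/\lambda_1$ have bounded height and degree at most $d(d-1)$. By Northcott's theorem they lie in a computable finite set. Let $s_i$ be their elementary symmetric functions, so that $\lambda_1^is_i\in\mathbb Q$. The indices $i$ with $s_i\ne0$ have greatest common divisor 1, since a polynomial in $X^g$ with $g>1$ is degenerate. Choose integers $k_i$, supported on these indices, with $\sum ik_i=1$. Then $\lambda_1\prod s_i^{k_i}\in\mathbb Q^*$. So the $\alpha_i$ determine the scaling class, effectively.

For sharpness, take $f_t=X^d-tX-t$. Its Galois group over $\mathbb Q(t)$ contains a $d$-cycle and a $(d-1)$-cycle, from the ramification above $0$ and $\infty$. It is therefore doubly transitive. By Hilbert's irreducibility theorem, the same holds for infinitely many positive integers $t$.

These $f_t$ lie in distinct scaling classes and satisfy the gcd condition above. The preceding argument thus shows that $H\to\infty$ along them. In particular, they are eventually non-degenerate. Consider the solution given by
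$$\sum_{n\ge0} u_nz^n=\frac{z^{d-1}}{1-tz^{d-1}-tz^d}.$$
It vanishes at $n=0,\dots,d-2$. It also vanishes at $n=d-1+g$ for each of the $\binom{d-1}2$ positive integers $g$ outside the semigroup generated by $d-1$ and $d$. This gives $\binom d2$ zeros. ∎

**Proof of Theorem 3.** In each part we take a hyperplane $V$, put $n_1=0$ and $U_1=V$, and attach a line $U_j$ to each of the zeros $n_2<\dots<n_m$. If the gap condition holds, Theorem 4 gives
$$m-1\le\binom d2-(d-1)=\binom{d-1}2,$$
and a greedy covering finishes the proof.

(a) Use $V=\{\sum c_ix_i=0\}$ with $\theta_1=\theta$, and $U_j=\langle(1,\dots,1)\rangle$ with $\theta_j=0$ for $j\ge2$. For optimality, take the power sums $p_n$ of the roots of $f_t$. They satisfy $\sum_{n\ge1}p_nz^n/n=-\log(1-tz^{d-1}-tz^d)$. So they have $\binom{d-1}2$ positive zeros, while $\theta=0$ and $H\to\infty$.

(b) Use $V=\{\sum x_i=0\}$ with $\theta_1=0$. Let $U_j$ be spanned by the coefficient vector of a sequence vanishing at $n_j$.

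(c) Use the same $V$ as in (b), and $U_j=\langle(P_i(n_j))_i\rangle$. There is a computable $b$ with $h(P_i(n))\le b\log n$ for $n\ge3$. Choose $c\ge C(1+3b)/H$. Choose $N\ge3$ beyond the integer roots of the $P_i$, and so large that $yH/2\ge C(1+2b\log y)$ for $y\ge N$. If $x\ge N$ and $y\ge x+c\log x$, then $(y-x)H\ge C(1+b\log x+b\log y)$, as one sees by treating $y\le x^2$ and $y>x^2$ separately. So the gap condition holds. ∎

## 3. A Wronskian inequality

Let $F$ be a field of characteristic zero. We multiply vectors in $F^d$ coordinatewise. Call a subspace $\mathcal L\subset F^d$ *separating* if for all $i\ne j$ it contains a vector whose $i$-th and $j$-th coordinates differ. It then contains a vector with pairwise distinct coordinates. So every subspace stable under $\mathcal L$ is a sum of coordinate axes.

Let $\mathcal L$ be separating, and let $T\subset F^d$ be a subspace containing no coordinate axis. Put $T^{[-1]}=F^d$ and, for $k\ge0$,
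$$T^{[k]}=\{v:\ \ell_1\cdots\ell_i\,v\in T\text{ for all }0\le i\le k\text{ and all }\ell_1,\dots,\ell_i\in\mathcal L\}.$$
Thus $T^{[0]}=T$ and $\mathcal LT^{[k]}\subset T^{[k-1]}$. If $T^{[k]}=T^{[k+1]}$ for some $k\ge0$, this space is $\mathcal L$-stable, hence zero. So the dimensions decrease strictly until they reach zero. Define
$$\nu(T,\mathcal L)=\sum_{k\ge0}\dim T^{[k]}.$$
Then
$$\dim T\le\nu(T,\mathcal L)\le\binom{\dim T+1}2.\tag{2}$$
Shrinking $\mathcal L$ cannot decrease $\nu$.

**Lemma 5.** *Let $K\subset F$ be a subfield. Let $\mathcal L\subset\mathcal L'$ be separating, with $\mathcal L'$ defined over $K$. Let $T_1,\dots,T_p$ be subspaces defined over $K$, let $Y_1,\dots,Y_p\in(F^*)^d$, and let $\sigma_1,\dots,\sigma_p\in K$ be distinct. Suppose that for each $\ell\in\mathcal L$ there is a $K$-derivation $\partial_\ell$ of $F$ with*
$$\partial_\ell Y_a=\sigma_a\,\ell\,Y_a\qquad(1\le a\le p).$$
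*If $T=\sum_aY_aT_a$ contains no coordinate axis, then*
$$\nu(T,\mathcal L)\ge\sum_a\nu(T_a,\mathcal L').$$

*Proof.* We construct a polynomial whose degree is the left side, and which has at least as many roots, with multiplicity, as the right side.

The annihilator of $T^{[k]}$ is spanned by the products $\ell_1\cdots\ell_i\,c$ with $i\le k$, $\ell_1,\dots,\ell_i\in\mathcal L$ and $c\in T^\perp$. So $F^d$ has a basis of such products in which exactly $\dim T^{[k-1]}-\dim T^{[k]}$ have length $k$. The lengths add up to $\nu(T,\mathcal L)$.

Extend the derivations to $F[X]$ by $\partial_\ell X=0$. Replace each basis vector $\ell_1\cdots\ell_k\,c$ by
$$(\partial_{\ell_1}+X\ell_1)\cdots(\partial_{\ell_k}+X\ell_k)\,c\ \in F[X]^d.$$
This row has degree $k$ and leading coefficient $\ell_1\cdots\ell_k\,c$. So the determinant $W(X)$ of the $d$ rows is non-zero, of degree exactly $\nu(T,\mathcal L)$.

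Fix $a$. Put $z=X-\sigma_a$ and $S_k=Y_aT_a^{[k]}$, where $T_a^{[k]}$ is formed with $\mathcal L'$. The space $T_a^{[k]}$ is defined over $K$, so it is stable under each $\partial_\ell$. Hence, for $\ell\in\mathcal L$,
$$(\partial_\ell-\sigma_a\ell)S_k\subset S_k,\qquad \ell S_k\subset S_{k-1}.$$

Call $u\in F[X]^d$ *good* if $z^{k+1}$ divides $\langle u,v\rangle$ for all $k\ge0$ and all $v\in S_k$. Every $c\in T^\perp$ is good. If $u$ is good, so is $(\partial_\ell+X\ell)u$, because
$$\langle(\partial_\ell+X\ell)u,v\rangle=\partial_\ell\langle u,v\rangle-\langle u,(\partial_\ell-\sigma_a\ell)v\rangle+z\langle u,\ell v\rangle$$
and $\partial_\ell z=0$. So all our rows are good.

Pair the rows with a basis of $F^d$ adapted to the flag $(S_k)$. This shows that $W$ vanishes at $\sigma_a$ to order at least $\sum_{k\ge0}\dim S_k=\nu(T_a,\mathcal L')$. Sum over $a$. ∎

## 4. Monomial maps and logarithmic forms

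Let $Z\subset\mathbb G_m^M$ be an irreducible variety of dimension $e$ over an algebraically closed field $F$ of characteristic zero. Denote the coordinates by $x_1,\dots,x_M$. Choose a smooth projective model $\mathcal X$ of $Z$, with a simple normal crossings divisor $E$ containing all zeros and poles of the $x_i$.

A *corner* is a point $P$ where $e$ components of $E$ meet. If $z_1,\dots,z_e$ are local equations of these components, then
$$x_i=(\text{unit})\cdot\prod_kz_k^{b_{ik}}$$
near $P$. Let $b_P=(b_{ik})$, and let $\pi_P\in\bigwedge^e\mathbb Z^M$ be the wedge product of its columns.

Let $\psi$ be an integer $e\times M$ matrix with rows $\psi_1,\dots,\psi_e$. Write $\deg_Z\psi$ for the degree of the map $(x^{\psi_1},\dots,x^{\psi_e}):Z\to\mathbb G_m^e$, with value $0$ if the map is not dominant. Note that $\det(\psi b_P)=\langle\psi_1\wedge\dots\wedge\psi_e,\pi_P\rangle$.

The next lemma is a form of the Sturmfels–Tevelev formula [ST].

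**Lemma 6.** *If $s\in\mathbb R^e$ has $\mathbb Q$-linearly independent coordinates, then*
$$\deg_Z\psi=\sum_{P:\ s\in\psi b_P\mathbb R_{>0}^e}|\det\psi b_P|.$$
*Consequently*
$$\max_P|\det\psi b_P|\le\deg_Z\psi\le\sum_P|\det\psi b_P|.\tag{3}$$

*Proof.* If some $\psi b_P$ is non-singular, a monomial valuation at $P$ with independent weights shows that the $x^{\psi_i}$ are algebraically independent. So both sides vanish if the map is not dominant.

Suppose it is dominant. Let $v_0$ be the monomial valuation of $F(x^{\psi_1},\dots,x^{\psi_e})$ with weights $s$. Its residue field is $F$, which is algebraically closed of characteristic zero. So $\deg_Z\psi$ is the sum of the ramification indices of the extensions $v$ of $v_0$ to $F(Z)$.

The values $v(x^{\psi_i})$ are $\mathbb Q$-linearly independent. So the centre of $v$ on $\mathcal X$ lies on $e$ components of $E$, and is a corner $P$. The vector $(v(z_k))_k$ equals $(\psi b_P)^{-1}s$, and its coordinates are positive and independent. This determines $v$ as a monomial valuation at $P$, with ramification index $|\det\psi b_P|$. Conversely, each corner in the sum yields such an extension.

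For the lower bound in (3), choose $s$ in the cone of a given corner. ∎

Now let $Z=Z_1\times\dots\times Z_k$, with $Z_l\subset\mathbb G_m^{M_l}$ of dimension $e_l$, and use the product model. Its corners are the tuples of corners, and each $b_P$ is block diagonal. Given positive integers $D_1,\dots,D_k$ and $a\in\mathbb Z^M$, let $Da$ be obtained by multiplying the $l$-th block of $a$ by $D_l$. Applying $D$ to the rows of $\psi$ only rescales the columns of $\psi b_P$ by positive numbers. So Lemma 6 gives
$$\deg_Z(D\psi)=D_1^{e_1}\cdots D_k^{e_k}\deg_Z\psi.\tag{4}$$

For $\eta\in\bigwedge^eF^M$, let $\omega_\eta$ be the $e$-form obtained by replacing the $i$-th basis vector by $dx_i/x_i$. The following is a special case of Deligne's theory of logarithmic forms [De].

**Lemma 7.** *The form $\omega_\eta$ vanishes on $Z$ if and only if $\langle\eta,\pi_P\rangle=0$ for every corner $P$.*

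*Proof.* The number $\langle\eta,\pi_P\rangle$ is the iterated residue of $\omega_\eta$ at $P$. This gives one direction.

For the other, we may take $F=\mathbb C$. We prove the following by induction on $e$. Let $\omega$ be a linear combination of forms $d\log f_1\wedge\dots\wedge d\log f_e$, where the $f_i$ are units on $\mathcal X\setminus E$. If all corner residues of $\omega$ vanish, then $\omega=0$. The case $e=0$ is trivial.

The residue of $\omega$ along a component of $E$ is a form of the same kind. Indeed, in each term a unimodular change makes $f_2,\dots,f_e$ have order zero along that component. By induction these residues vanish, so $\omega$ is holomorphic on $\mathcal X$.

A non-zero term of $\omega$ is a multiple of $f^*\alpha$. Here $f=(f_1,\dots,f_e):\mathcal X\dashrightarrow(\mathbb P^1)^e$ is generically finite, and $\alpha$ is the standard logarithmic form. The trace $f_*\omega$ is a holomorphic $e$-form on $(\mathbb P^1)^e$, so it is zero. Therefore
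$$\int_{\mathcal X}\omega\wedge\overline{f^*\alpha}=\int f_*\omega\wedge\overline\alpha=0 .$$
The first integral converges absolutely, since $f^*\alpha$ has only logarithmic poles. Summing over the terms gives $\int\omega\wedge\overline\omega=0$, so $\omega=0$. ∎

## 5. A height inequality at several scales

The height of a tuple means the maximum of the heights of its entries. We write $h_{\mathbb P}$ for the projective height of a vector, or of the coefficient vector of a polynomial. Sums over places carry the usual weights, so that $h(x)=\sum_v\log^+|x|_v$.

### Two quoted results

**Siegel's lemma** (Bombieri–Vaaler; see [BG, §2.9]). *A homogeneous linear system over a number field $K$, with $N$ unknowns and matrix $\mathcal A$ of rank $0<\rho<N$, has a non-zero solution of projective height at most*
$$\frac{\rho}{N-\rho}\big(h_{\mathbb P}(\mathcal A)+\log N\big)+O_K(1).$$

Let $t=(t_1,\dots,t_k)$, where $t_l$ is a block of $e_l$ variables. The *index* of a power series $\sum g_\beta(t-t^0)^\beta$ with respect to $(d_1,\dots,d_k)$ is the minimum of $\sum_l|\beta_l|/d_l$ over those $\beta$ with $g_\beta\ne0$.

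**Product theorem** (Faltings [Fa]; effective versions in [Ev, Ré1]). *Given $e_1,\dots,e_k$ and a rational $\varepsilon>0$, one can compute $L_0$ with the following property. Let $G\in\overline{\mathbb Q}[t]$ be non-zero, of degree at most $d_l$ in $t_l$, where $d_l\ge L_0d_{l+1}$ for $l<k$ and $d_k\ge L_0$. Suppose $G$ has index greater than $\varepsilon$ at an algebraic point $t^0$. Then for some $l$ there is a non-zero polynomial $G_l(t_l)$ with*
$$G_l(t_l^0)=0,\qquad\deg G_l\le L_0,\qquad d_l\,h_{\mathbb P}(G_l)\le L_0\big(h_{\mathbb P}(G)+d_1+\dots+d_k\big).$$

The references give a proper subvariety through $t_l^0$ with such degree and height bounds, and its Chow form supplies $G_l$. The case $k=1$ follows from $k=2$ by adding a dummy variable with $d_2=1$ and giving it a value of sufficiently large height.

### The inequality

A *chart* for a point $\xi\in\mathbb G_m^M$ consists of polynomials $Q(t,w)$, $p_i^\pm(t,w)$ for $1\le i\le M$, and $q(t)$, together with a point $(t^0,w^0)$. Here $t$ is a block of $e\ge1$ variables and $w$ is one variable. We require:

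- $Q$ is irreducible and monic in $w$, and $p_i^+p_i^-\equiv q^2\pmod Q$;
- at $(t^0,w^0)$ we have $Q=0$ and $q\cdot\partial Q/\partial w\ne0$;
- the functions $x_i=p_i^+/q$ map $\{Q=0\}$ birationally onto a subvariety $Z\subset\mathbb G_m^M$, and send $(t^0,w^0)$ to $\xi$.

For vectors $\psi_0,\dots,\psi_M$ and a set $J$ of indices, let $\psi_J$ be the matrix with rows $\psi_\alpha$, $\alpha\in J$.

**Proposition 8.** *Fix positive integers $c$ and $M=M_1+\dots+M_k$, a rational $\varepsilon>0$, and vectors $\psi_0,\dots,\psi_M\in\mathbb Z^M$ with $\psi_1,\dots,\psi_M$ linearly independent. One can compute an integer $L$ with the following property.*

*For each $l$, let $\xi_l\in\mathbb G_m^{M_l}(\overline{\mathbb Q})$ have a chart over $\overline{\mathbb Q}$, with variety $Z_l$, whose polynomials have degree at most $c$ and coefficients of height at most $\gamma_l$. Let $D_1,\dots,D_k$ be positive integers. Put $\xi=(\xi_l)_l$, $Z=\prod Z_l$, $e=\dim Z$, and*
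$$\Gamma=\max_lD_l(1+\gamma_l),\qquad R=\max_lD_l\,h(t_l^0,w_l^0).$$
*Assume:*

*(i) $D_l\ge LD_{l+1}$ for $l<k$;*

*(ii) for each $l$, no non-zero polynomial of degree at most $L$ with coefficients of height at most $L\Gamma/D_l$ vanishes at $t_l^0$;*

*(iii) $\sum_{J\ni0}\deg_Z\psi_J\le\frac12\sum_{J\not\ni0}\deg_Z\psi_J$, where $J$ runs over the $e$-element subsets of $\{0,\dots,M\}$.*

*Then*
$$h(\xi^{D\psi_0})\le\sum_{\alpha=1}^Mh(\xi^{D\psi_\alpha})+\varepsilon R+L\Gamma.$$

*Proof.* The positive integers $c_1,c_2,\dots$ below are computable from $c$, the $M_l$ and the $\psi_\alpha$. We fix a number field containing all the data and let an integer $B$ tend to infinity. Note that $\Gamma\ge D_l\ge1$.

**Step 1: counting monomials.** Put $\phi_\alpha=D\psi_\alpha$ and
$$\Delta=\sum_{\alpha\ge1}[0,1]\phi_\alpha,\qquad\Delta'=\Delta+[0,1]\phi_0.$$
On the toric variety of $\Delta$, the ample bundle attached to $\Delta$ is the pull-back of $\mathcal O(1,\dots,1)$ under the map $(x^{\phi_\alpha})_{\alpha\ge1}$ to $(\mathbb P^1)^M$. Its degree on the closure of $Z$ is therefore $e!\,S$, where $S=\sum_{J\not\ni0}\deg_Z\phi_J$. In particular $S>0$.

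By Serre vanishing and the Hilbert polynomial, the monomials with exponent in $B\Delta$ span a space of functions on $Z$ of dimension $(S+o(1))B^e$. The same holds for $\Delta'$, with $S'=\sum_J\deg_Z\phi_J$. By (iii) and (4), $S'\le\frac32S$.

**Step 2: an identity of small height.** Choose monomials with exponents in $B\Delta$ that form a basis of the first space. We seek linear combinations $f,g$ of them such that
$$f=x^{B\phi_0}g\quad\text{on }Z.\tag{5}$$
By Step 1, for large $B$ the rank of this system is at most $4/5$ of the number of unknowns.

The ring $\mathcal R=\bigotimes_l\overline{\mathbb Q}[t_l,w_l]/(Q_l)$ is a domain. It is free of rank at most $c^k$ over $\overline{\mathbb Q}[t]$, with a basis of monomials in the $w_l$. An exponent $a\in B\Delta'$ has $\ell^1$-norm at most $c_1BD_l$ in block $l$. Put $q^*=\prod_lq_l^{c_1BD_l}$. Then $q^*x^a\in\mathcal R$ is a product containing, for each $l$, exactly $c_1BD_l$ factors from among $q_l$ and the $p_{l,i}^\pm$.

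Consider the matrices of multiplication by these elements $q^*x^a$. Their entries have degree at most $c_2BD_l$ in $t_l$. The vector of all their coefficients, taken over all $a$, has projective height at most $c_2B\Gamma$. This follows from submultiplicativity of the Gauss norm at finite places, and of the sum of the absolute values of the coefficients at infinite places.

Multiply (5) by $q^*$ and apply Siegel's lemma. For large $B$ we obtain a non-zero solution with
$$h_{\mathbb P}(f,g)\le c_3B\Gamma.$$
The chosen monomials are independent on $Z$, so neither $f$ nor $g$ vanishes identically on $Z$.

**Step 3: the index is small.** Let $G(t)$ be the determinant of multiplication by $q^*g$ on $\mathcal R$. It is non-zero, has degree at most $c_4BD_l$ in $t_l$, and satisfies $h_{\mathbb P}(G)\le c_4B\Gamma$. By the Cayley–Hamilton theorem, $q^*g$ divides $G$ in $\mathcal R$.

At the marked point, $t-t^0$ is a system of local coordinates and $q^*$ is a unit. So the index of $g$ there is at most that of $G$.

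Fix a rational $\varepsilon'>0$. Suppose the index of $G$ with respect to $(BD_l)_l$ exceeded $\varepsilon'$. Apply the product theorem with $d_l=c_4BD_l$ and $\varepsilon'/c_4$, as (i) permits when $L\ge L_0$. We obtain a polynomial vanishing at some $t_l^0$, of degree at most $L_0$ and projective height at most $(k+1)L_0\Gamma/D_l$. Normalise one of its coefficients to be 1. If $L\ge(k+1)L_0$, this contradicts (ii).

Hence a non-zero Taylor coefficient $g_\beta$ of minimal weight satisfies
$$\sum_l|\beta_l|/D_l\le\varepsilon'B.$$
By minimality and (5), $f_\beta=\xi^{B\phi_0}g_\beta$. Therefore
$$B\,h(\xi^{\phi_0})=h_{\mathbb P}(f_\beta:g_\beta).\tag{6}$$

**Step 4: estimating the Taylor coefficients.** Consider the $l$-th chart, and write $t=t^0+T$, $w=w^0+W$. After division by $\partial Q/\partial w\,(t^0,w^0)$, the equation $Q=0$ becomes $W=\Phi(T,W)$. The polynomial $\Phi$ contains neither of the monomials $1$ and $W$.

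For a place $v$, let $E_v$ be the maximum of 1 and the absolute values of the coefficients, in $T$ and $W$, of $\Phi$, of $q/q(t^0)$, and of the $p_i^+/p_i^+(t^0,w^0)$. Rescaling $T$ by $E_v^{-2}$ and $W$ by $E_v^{-1}$ makes the coefficients of the equation and of these polynomials at most 1 in absolute value.

By the implicit function theorem, each $x_i$ is therefore analytic on the polydisc $|T|_v<\rho_{l,v}:=\delta_vE_v^{-2}$. At a finite place we take $\delta_v=1$, and then $|x_i/\xi_i|_v=1$ on the polydisc. At an infinite place we take a small computable constant $\delta_v$, so that $\frac12\le|x_i/\xi_i|_v\le2$. The elementary height inequalities give
$$\sum_v\log(1/\rho_{l,v})\le c_5\big(1+\gamma_l+h(t_l^0,w_l^0)\big)\le c_5(\Gamma+R)/D_l.$$

For $a\in B\Delta$ we have $\log|\xi^a|_v\le B\sum_{\alpha\ge1}\log^+|\xi^{\phi_\alpha}|_v$. So Cauchy's inequality gives
$$\log|(x^a)_\beta|_v\le B\sum_{\alpha\ge1}\log^+|\xi^{\phi_\alpha}|_v+\sum_l|\beta_l|\log(1/\rho_{l,v}),$$
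with an additional term $c_1kB\Gamma\log2$ at infinite places. Summing over all places and using (6), we get
$$B\,h(\xi^{\phi_0})\le B\sum_{\alpha\ge1}h(\xi^{\phi_\alpha})+c_5\varepsilon'B(\Gamma+R)+c_6B\Gamma+O(\log B).$$
Take $\varepsilon'=\varepsilon/c_5$ and $L\ge\max\{(k+1)L_0,\ c_6+\varepsilon\}$. Divide by $B$ and let $B\to\infty$. ∎

## 6. Proof of Theorem 4

The case $m=1$ is trivial. A counterexample with $m>\binom d2+1$ remains one after truncation to $m=\binom d2+1$. So we assume $2\le m\le\binom d2+1$. We fix $d$ and $\kappa$.

### 6.1. Passing to a limit

To prove only that $C$ exists, one can take an ultraproduct of counterexamples for $C=1,2,\dots$ and go directly to §6.2. To obtain computability, we record which properties of that ultraproduct are used.

Consider structures consisting of:

- an algebraically closed field $F$ of characteristic zero;
- an ordered field $\mathsf R$, with a discretely ordered subring $\mathsf Z$ in which every element of $\mathsf R$ has an integer part;
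- a power map $F^*\times\mathsf Z\to F^*$ satisfying the laws of exponents;
- a function $h:F\to\mathsf R_{\ge0}$ with $h(0)=0$.

Let $\mathsf T$ be the first-order theory of such structures, with the following further axioms:

- $h(xy)\le h(x)+h(y)$, $\ h(x+y)\le h(x)+h(y)+1$, and $h(x^n)=|n|h(x)$;
- for each degree, a root of a monic polynomial with coefficients $a_i$ has height at most $1+\sum h(a_i)$;
- every instance of Proposition 8, with its computed constant $L$.

For polynomials of bounded degree over an algebraically closed field, irreducibility, birationality and degrees of rational maps are effectively definable. So each instance of Proposition 8 is a first-order sentence. Thus $\mathsf T$ is recursively enumerable, and it holds in $(\overline{\mathbb Q},\mathbb R,\mathbb Z)$.

For a given integer $C$, the assertion of Theorem 4 is a sentence $\Phi_C$. We show that $\mathsf T$ implies some $\Phi_C$. By Gödel's completeness theorem, enumerating the consequences of $\mathsf T$ then finds a valid $C$.

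Suppose that $\mathsf T$ implies no $\Phi_C$. There are finitely many choices of $m$, $r$ and the $\dim U_j$. So by compactness, some model of $\mathsf T$ contains one configuration that is a counterexample for every ordinary integer $C$. We derive a contradiction from it.

### 6.2. Scales

For $b>0$, write $a=o(b)$ if $|a|\le\varepsilon b$ for every rational $\varepsilon>0$. Write $a=O(b)$ if $|a|\le nb$ for some ordinary integer $n$.

Dividing $A$ by $\lambda_1$, we assume $\lambda_1=1$, so that $h(\lambda_i)\le\kappa H$. For $1\le j<m$ put
$$g_j=n_{j+1}-n_j,\qquad y_j=(\lambda_1^{g_j},\dots,\lambda_d^{g_j}).$$
By construction,
$$1+\theta_j+\theta_{j+1}=o(g_jH).\tag{7}$$

Put $j$ and $j'$ in the same class if $g_j=O(g_{j'})$ and $g_{j'}=O(g_j)$. Call the classes $J_1,\dots,J_k$, and let $N_l$ be the largest gap in $J_l$. Order them so that $N_l=o(N_{l+1})$. For $j\in J_l$, let $\tau_j\in(0,1]$ be the real number with $g_j/N_l=\tau_j+o(1)$.

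Define
$$K_l=\{x\in F:h(x)=o(N_lH)\}\quad(1\le l\le k),\qquad K_{k+1}=F.$$
By (7) and the height axioms, $K_1\subset\dots\subset K_{k+1}$ are algebraically closed fields.

Let $\xi_l=(y_j)_{j\in J_l}$. Its entries lie in $K_{l+1}$, but not all in $K_l$. Let $Z_l$ be the irreducible variety over $K_l$ with generic point $\xi_l$, and let $e_l\ge1$ be its dimension. Put
$$Z=\prod_lZ_l\subset\mathbb G_m^M,\qquad M=d(m-1),\qquad e=\sum_le_l .$$
Choose a model of each $Z_l$ over $K_l$ as in §4, and give $Z$ the product model.

Choose a transcendence basis $t_l^0$ of $K_l(\xi_l)$ over $K_l$, and a primitive element $w_l^0$ that is integral over $K_l[t_l^0]$. This gives a chart for $\xi_l$ with coefficients in $K_l$, and $h(t_l^0,w_l^0)=O(N_lH)$. Put
$$D_l=\lfloor N_k/N_l\rfloor,\qquad R_0=N_kH.$$

In Proposition 8 we then have $\Gamma=o(R_0)$ and $R=O(R_0)$. Condition (i) holds for every ordinary $L$. So does (ii), because elements of height at most $L\Gamma/D_l$ lie in $K_l$, and $t_l^0$ is algebraically independent over $K_l$. Since $\varepsilon$ is arbitrary, we conclude that
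$$h(\xi^{D\psi_0})\le\sum_{\alpha=1}^Mh(\xi^{D\psi_\alpha})+o(R_0)\tag{8}$$
whenever $\psi_0,\dots,\psi_M\in\mathbb Z^M$ satisfy (iii) and $\psi_1,\dots,\psi_M$ are linearly independent.

For $a=(a_{ji})\in\mathbb R^M$, put
$$\|a\|=\sum_{i=1}^d\Big|\sum_j\tau_ja_{ji}\Big|.$$
For $j\in J_l$ we have $D_lg_j=(\tau_j+o(1))N_k$. Hence
$$h(\xi^{Da})\le(\kappa\|a\|+o(1))R_0\qquad(a\in\mathbb Z^M).\tag{9}$$

### 6.3. The tangent space

Let $\mathcal W_l$ be the space of vectors $\partial\xi_l/\xi_l$, where $\partial$ runs over the $K_l$-derivations of $F$. In characteristic zero, derivations extend from subfields. So $\mathcal W_l$ has dimension $e_l$ and is defined over $K_l(\xi_l)\subset K_{l+1}$. Let $\varpi_l$ be its Plücker vector, with entries in $K_{l+1}$. Put $\mathcal W=\bigoplus_l\mathcal W_l\subset F^M$.

Fix an embedding $\overline{\mathbb Q}\subset K_1$. We claim that for $\eta\in\bigwedge^e\overline{\mathbb Q}^M$,
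$$\langle\eta,\varpi_1\wedge\dots\wedge\varpi_k\rangle=0\iff\langle\eta,\pi_P\rangle=0\text{ for every corner }P\text{ of }Z.\tag{10}$$

By Lemma 7 over $K_l$, a linear functional with coefficients in $K_l$ kills $\varpi_l$ if and only if it kills $\pi_{P_l}$ for every corner $P_l$ of $Z_l$. Apply this for $l=k,k-1,\dots,1$ to the functionals
$$\langle\eta,\ \varpi_1\wedge\dots\wedge\varpi_{l-1}\wedge(\,\cdot\,)\wedge\pi_{P_{l+1}}\wedge\dots\wedge\pi_{P_k}\rangle,$$
whose coefficients do lie in $K_l$. This proves (10).

Call a family $a_1,\dots,a_p\in\mathbb R^M$ *free* if $p\le e$ and
$$\langle a_1\wedge\dots\wedge a_p\wedge\eta',\pi_P\rangle\ne0$$
for some corner $P$ and some $\eta'\in\bigwedge^{e-p}\mathbb R^M$. One may take $\eta'$ to be a wedge of vectors from any given basis. Subfamilies of free families are free. By (10), a family with real algebraic entries is free if and only if it is linearly independent as a family of linear forms on $\mathcal W$. In particular, the empty family is free.

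### 6.4. Constructing the derivations

Let $\mathbf e_{ji}$ be the standard basis of $\mathbb R^M$. Put
$$a_{ji}=\tau_1\mathbf e_{ji}-\tau_j\mathbf e_{1i}\qquad(2\le j<m,\ 1\le i\le d).$$
Then $\|a_{ji}\|=0$, and the $a_{ji}$ together with the $\mathbf e_{1i}$ form a basis of $\mathbb R^M$. Let $\rho$ be the largest size of a free subfamily of the $a_{ji}$.

**Claim.** *Let $\chi=\mathbf e_{1i}-\mathbf e_{1i'}$ with $i\ne i'$. Then $\chi$, together with some $\rho$ of the vectors $a$, forms a free family.*

Suppose not. Take rational numbers $\delta,\varepsilon\in(0,1)$. Put $\psi_0=\delta\chi$, and let $\psi_1,\dots,\psi_M$ consist of the vectors $a$ and the vectors $\varepsilon\mathbf e_{11},\dots,\varepsilon\mathbf e_{1d}$.

If $0\in J$ and $\det\psi_Jb_P\ne0$, then $\psi_J$ contains at most $\rho-1$ vectors $a$. So it contains at least $e-\rho$ of the vectors scaled by $\varepsilon$. Hence
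$$\Sigma_1:=\sum_{J\ni0}\sum_P|\det\psi_Jb_P|\le c'\delta\,\varepsilon^{e-\rho}.$$

On the other hand, a free family of $\rho$ vectors $a$ extends, within our basis, to a free family of size $e$. By maximality of $\rho$, no added vector is an $a$. Hence
$$\Sigma_0:=\max_{J\not\ni0}\max_P|\det\psi_Jb_P|\ge c''\varepsilon^{e-\rho}.$$

The positive constants $c',c''$ do not depend on $\delta$ or $\varepsilon$. Fix $\delta<c''/(2c')$. Then $\Sigma_1<\frac12\Sigma_0$ for every $\varepsilon$.

This strict inequality, and the independence of $\psi_1,\dots,\psi_M$, survive small perturbations. So we may replace the vectors $a$ by nearby rational vectors, keeping both properties and ensuring $\|\psi_\alpha\|\le\varepsilon$ for all $\alpha\ge1$. Now multiply $\psi_0,\dots,\psi_M$ by a common denominator $u$. This multiplies both $\Sigma_0$ and $\Sigma_1$ by $u^e$. By (3), the resulting integer vectors satisfy (iii).

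By the lower bound in (1), the left side of (8) is at least $(u\delta\tau_1-o(1))R_0$. By (9), the right side is at most $(uM\kappa\varepsilon+o(1))R_0$. So $\delta\tau_1\le M\kappa\varepsilon$, which is false for small $\varepsilon$. This proves the claim.

The value of $\rho$, and the claim for all pairs $i\ne i'$, are expressed by finitely many polynomial equations and inequations in the $\tau_j$, with rational coefficients. A non-empty semialgebraic set defined over $\mathbb Q$ has a real algebraic point. So there are positive real algebraic numbers $\tau_j'$ satisfying the same conditions. We regard them as elements of $K_1$.

With $\tau'$ in place of $\tau$, the linear forms $a_{ji}$ have rank $\rho$ on $\mathcal W$, by §6.3. Adjoining any one $\chi$ raises the rank. So for each $\chi$, some vector of $\mathcal W$ is killed by all the $a_{ji}$ but not by $\chi$. The vectors killed by all the $a_{ji}$ are exactly those of the form $(\tau_j'\ell)_j$ with $\ell\in F^d$.

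Define $\mathcal L_0=F^d$ and
$$\mathcal L_l=\{\ell\in\mathcal L_{l-1}:\ (\tau'_j\ell)_{j\in J_l}\in\mathcal W_l\}.$$
We have established three facts.

1. The space $\mathcal L_k$ is separating, and hence so is every $\mathcal L_l$.
2. The space $\mathcal L_{l-1}$ is defined over $K_l$.
3. For each $\ell\in\mathcal L_l$, there is a $K_l$-derivation $\partial_\ell$ of $F$ with $\partial_\ell y_j=\tau_j'\,\ell\,y_j$ for all $j\in J_l$.

### 6.5. Summing over the scales

An *$l$-cluster* is a maximal interval $I\subset\{1,\dots,m\}$ whose internal gaps all belong to $J_1\cup\dots\cup J_l$. The $0$-clusters are the singletons, and the only $k$-cluster is $\{1,\dots,m\}$. Put $n_I=n_{\min I}$ and
$$T_I=\sum_{j\in I}A^{n_j-n_I}U_j\ \subset\ A^{-n_I}V.$$
This space has dimension at most $r$ and contains no coordinate axis. We prove by induction on $l$ that every $l$-cluster satisfies
$$\nu(T_I,\mathcal L_l)\ge\sum_{j\in I}\dim U_j.\tag{11}$$

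For $l=0$ this follows from (2). Let $l\ge1$, and split $I$ into its $(l-1)$-clusters $I_1,\dots,I_p$, listed from left to right. If $p=1$, then (11) follows from $\mathcal L_l\subset\mathcal L_{l-1}$.

Suppose $p\ge2$. Every $j\in I$ is adjacent to a gap of class at most $l$. So by (7), $U_j$ is defined over $K_l$. The vectors $y_j$ of class less than $l$ also have entries in $K_l$. Hence each $T_{I_a}$ is defined over $K_l$. We have
$$T_I=\sum_aY_aT_{I_a},\qquad Y_a=\prod_{\min I\le j<\min I_a}y_j .$$
By fact 3, for each $\ell\in\mathcal L_l$,
$$\partial_\ell Y_a=\sigma_a\,\ell\,Y_a,\qquad\sigma_a=\sum_{\substack{j\in J_l\\ \min I\le j<\min I_a}}\tau_j' .$$
The $\sigma_a$ lie in $K_l$, and they are distinct because the $\tau_j'$ are positive. By facts 1 and 2, Lemma 5 applies and gives
$$\nu(T_I,\mathcal L_l)\ge\sum_a\nu(T_{I_a},\mathcal L_{l-1}).$$
This proves (11).

Finally, take $l=k$ in (11) and use (2). We obtain
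$$\sum_{j=1}^m\dim U_j\le\binom{r+1}2 .$$
This contradicts the choice of the configuration and proves Theorem 4. ∎
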